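\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\va}{\mathbf{a}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\ux}{\underline{\mathbf{x}}}
\newcommand{\uB}{\underline{B}}
\newcommand{\lb}{\mathbf{lb}}
\newcommand{\ub}{\mathbf{ub}}
\newcommand{\vzero}{\overline{0}}
\newcommand{\vone}{\overline{1}}
\newcommand{\Id}{\mathit{Id}}
\newcommand{\Ne}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}{\texttt{step}}
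\newcommand{\solve}{\texttt{solve}}

\title{Computing Least Fixed Points of Positive Systems of Polynomials\\ with Polynomially Many Arithmetic Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fixed-point equations $X_i=f_i(X_1,\ldots,X_n)$, $1\le i\le n$, whose right-hand sides are arbitrary polynomials with nonnegative coefficients. For a system in the usual quadratic normal form, of size $L$, we compute lower and upper bounds with $k$ accurate bits on the least nonnegative solution using $O(n^4(n+\log L+\log k))$ arithmetic operations. Earlier bounds were exponential in $n$ and linear in $k$. For fixed $n$ the new bound is optimal, even for probabilistic systems. It follows that almost-sure termination of recursive Markov chains is many-one equivalent to PosSLP. For probabilistic systems we reduce the dependence on $L$ from linear to logarithmic, and obtain verifiable bounds in time quasi-linear in $L+k$.
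\end{abstract}

\section{Introduction}

This paper is about the cost of solving an equation system
\[
X_1=f_1(X_1,\ldots,X_n)\qquad\ldots\qquad X_n=f_n(X_1,\ldots,X_n)
\]
in which the $f_i$ are polynomials with nonnegative rational coefficients. We call $f=(f_1,\ldots,f_n)$ a \emph{system of positive polynomials} (SPP)~\cite{EKL}. It is a \emph{probabilistic system of polynomials} (PSP)~\cite{EGK} if the coefficients of each $f_i$ sum to at most~$1$. An SPP is \emph{feasible} if it has a nonnegative fixed point, and then it has a least one,~$\mu_f$. For example, the PSP
\[
f(X_1,X_2)=\left(\tfrac12X_1^2+\tfrac12\;,\;\tfrac12X_2^2+\tfrac12X_1\right)
\]
has $\mu_f=(1,1)$. It already shows the typical difficulty: an error $\epsilon$ in $X_1$ causes an error $\sqrt\epsilon$ in~$X_2$.

PSPs describe the extinction probabilities of branching processes and the termination probabilities of stochastic context-free grammars. General SPPs are needed for recursive Markov chains (RMCs) and the equivalent probabilistic pushdown automata, which model probabilistic programs whose procedures return values~\cite{EY,EKM}. Two problems are basic in all these settings:
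(1)~decide whether $f$ is feasible and, if so, compare a component of $\mu_f$ with $1$ or another given rational number; and
(2)~given $k$, compute lower and upper bounds on $\mu_f$ with $k$ accurate bits.
We write $L$ for the size of the input system.

For PSPs, Esparza, Gaiser and Kiefer~\cite{EGK} decide $\mu_f=(1,\ldots,1)$ with $O(n^3)$ arithmetic operations, and compute lower and upper bounds that converge linearly to~$\mu_f$. Etessami, Stewart and Yannakakis~\cite{ESY} later gave a polynomial-time approximation algorithm. They show that, once the components equal to $0$ or $1$ are removed, $O(L+\log k)$ Newton steps reach absolute error $2^{-k}$. They also show that the threshold problem for PSPs is equivalent to PosSLP, the problem of deciding whether a division-free straight-line program computes a positive integer~\cite{ABKM}.

Much less is known for general SPPs. Newton's method converges~\cite{EY,EKL}, but it can need $k2^{n-1}$ steps for $k$ bits~\cite{EKL}. The best upper bound we know, due to Stewart, Etessami and Yannakakis~\cite{SEY}, is accordingly exponential in $n$ and linear in~$k$. Problem~(1) is PosSLP-hard, and so is every nontrivial approximation of the termination probability of an RMC~\cite{EY}. The upper bounds for Problem~(1) come from the existential theory of the reals. They are PSPACE and, by two recent preprints, the counting hierarchy~\cite{Mei,OAI}.

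Our first result solves both problems for \emph{all} SPPs with $O(n^4(n+\log L+\log k))$ arithmetic operations (Theorem~\ref{thm:main}). No assumption on connectivity, criticality or conditioning is made. This closes the complexity gap: Problem~(1), and in particular almost-sure termination of RMCs, is many-one equivalent to PosSLP (Corollary~\ref{cor:posslp}). The dependence on $L$ and $k$ is optimal, already for PSPs with four variables (Proposition~\ref{prop:lower}).

Our second result concerns PSPs (Theorem~\ref{thm:psp}). Here $O(n\log L+\log k)$ steps suffice, in place of the $O(L+\log k)$ steps of~\cite{ESY}. With rounding, the running time on a Turing machine is polynomial in $n$ and quasi-linear in $L+k$. As in~\cite{EGK}, the computed bounds can be verified by evaluating~$f$.

The algorithm rests on the following idea. After a Newton step we move on along one line for each variable. On such a line the corresponding equation becomes a univariate quadratic. If its two roots nearly coincide, which is the situation where Newton's method is slow, we jump to a point just short of the vertex of the parabola. For the analysis we bound the error by a multiple $\lambda\vv$ of a fixed vector. We show that there are only $5n$ exceptional values of~$\lambda$, and that the number of bits gained in one step can be made proportional to the logarithmic distance from the nearest of them.

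The use of a cone vector $\vv$, and the fact that a Newton step halves~$\lambda$, are due to Esparza, Kiefer and Luttenberger~\cite{EKL}. The choice of $\vv$ for PSPs is from~\cite{ESY}. Accelerations near a critical solution are known for special equations, for instance the double Newton step~\cite{GL} and the Perron iteration~\cite{MP}. Charging the progress to a few scales is in the spirit of the analysis of interior-point methods by Vavasis and Ye~\cite{VY}.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:alg} presents the algorithm for systems with a nonsingular solution, and Section~\ref{sec:general} removes this restriction. Section~\ref{sec:psp} treats PSPs, and Section~\ref{sec:concl} concludes. Two proofs are deferred to the appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{\em Vectors and matrices.}
We write $\vzero$ and $\vone$ for the all-zero and all-one vectors, $\Id$ for the identity matrix, $\rho$ for the spectral radius and $\|\cdot\|$ for the maximum norm. Maxima of vectors and the order $\le$ are componentwise, and $\vx\prec\vy$ means strict inequality in all components. Index sets as subscripts denote subvectors and submatrices. Logarithms have base~$2$.

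\begin{lemma}\label{lem:paths}
Let $P$ be a nonnegative matrix with $\rho(P)<1$. Let $Z=(\Id-P)^{-1}$, and let $\vw^j$ be the $j$-th column of $Z$ divided by $Z_{jj}$.
\begin{itemize}
\item[(a)] $Z\vu\ge(Z\vu)_j\,\vw^j$ for all $\vu\ge\vzero$. In particular, $Z_{mi}\ge \vw^j_mZ_{ji}$.
\item[(b)] If $P\vone\le\vone$, then $\vw^j\le\vone$.
\end{itemize}
\end{lemma}
\begin{proof}
$Z_{mi}$ is the total weight of the paths from $m$ to $i$. Splitting a path at its first visit to $j$ shows that $\vw^j_m$ is the weight of the paths from $m$ that end at their first visit to~$j$. So $\vw^j_mZ_{ji}$ is the weight of those paths from $m$ to $i$ that visit $j$, which gives~(a). In~(b), $\vw^j_m$ is a hitting probability.
\end{proof}

\paragraph{\em Systems of positive polynomials.}
A vector $\vx\ge\vzero$ with $f(\vx)\le\vx$ is a \emph{post-fixed point}. An SPP is feasible iff it has a post-fixed point, and then $\mu_f$ is the least one. The components that stay $0$ in the sequence $\vzero,f(\vzero),f(f(\vzero)),\ldots$ can be removed by a simple marking algorithm~\cite{EY,EKL}. So we assume $\mu_f\succ\vzero$ whenever $f$ is feasible.

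An SPP is in \emph{normal form} if every $f_i$ is either affine or a \emph{product} $q_iX_{i'}X_{i''}$ with $q_i>0$, where $i'=i''$ is allowed. With auxiliary variables, every SPP can be brought into normal form in polynomial time and with a linear increase in size, and PSPs remain PSPs~\cite{EY,ESY}. From now on $f$ is in normal form, has $n$ variables, and is encoded with at most $L$ bits. Put $q_i=0$ for affine $f_i$, and let $Q(\vu)_i=q_i\vu_{i'}\vu_{i''}$. With $f'$ the Jacobian, we have
\begin{equation}\label{eq:taylor}
f(\vx+\vu)=f(\vx)+f'(\vx)\vu+Q(\vu).
\end{equation}

A feasible SPP is \emph{noncritical} if $\rho(f'(\mu_f))<1$. A \emph{cone vector} is a vector $\vv\succ\vzero$ with $f'(\mu_f)\vv\le\vv$. We call $\vx$ \emph{safe} if $\vzero\le\vx\le\mu_f$ and $\vx\le f(\vx)$. The Newton operator is $\Ne(\vx)=\vx+(\Id-f'(\vx))^{-1}(f(\vx)-\vx)$.

\paragraph{\em Arithmetic operations.}
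An arithmetic operation is an exact addition, subtraction, multiplication, division or comparison of rational numbers. An algorithm starts from the constants $0$ and $1$, the integers in the input, and the numbers $L$ and~$k$.

\section{An algorithm for noncritical SPPs}\label{sec:alg}

In this section $f$ is a noncritical SPP, $\mu=\mu_f$, and $\vv$ is a cone vector. The algorithm does not know~$\vv$.

\subsection{A single step}

Algorithm~\ref{alg:step} improves a safe vector. It uses $O(n^3)$ arithmetic operations.

\begin{algorithm}[ht]
\KwIn{safe vector $\vx$, margin $0<\delta\le\frac12$}
\KwOut{safe vector $\vz\ge\Ne(\vx)$}
$A\leftarrow(\Id-f'(\vx))^{-1}$;\quad $\va\leftarrow A(f(\vx)-\vx)$\;
\For{$j=1,\ldots,n$}{
 $\vw^j\leftarrow$ the $j$-th column of $A$ divided by $A_{jj}$\;
 expand $\psi_j(s):=\big(A\,Q(\va+s\vw^j)\big)_j-s$ as $\gamma_js^2-\beta_js+\alpha_j$\;
 $s_j\leftarrow0$\;
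 \If{$\gamma_j>0$ {\upshape and} $\beta_j>0$ {\upshape and} $\psi_j\big((1-\delta)\beta_j/(2\gamma_j)\big)\ge0$}{$s_j\leftarrow(1-\delta)\beta_j/(2\gamma_j)$\;}
}
$\vy\leftarrow\vx+\va+\max_j s_j\vw^j$\;
$\vz\leftarrow\vx+\va+A\,Q(\vy-\vx)$\;
\caption{Procedure \texttt{step}}\label{alg:step}
\end{algorithm}

To explain the procedure, put $B=f'(\vx)$ and
\begin{equation}\label{eq:chord}
\ell^j(s)=\vx+\va+s\vw^j,\qquad C(\vu)=\vx+\va+A\,Q(\vu-\vx)=\vu+A(f(\vu)-\vu).
\end{equation}
The last equality follows from~\eqref{eq:taylor}. So $C$ is a Newton step with the Jacobian frozen at~$\vx$, and $\ell^j$ is a line through $\Ne(\vx)=\vx+\va$. The polynomial $\psi_j(s)$ equals $C(\ell^j(s))_j-\ell^j(s)_j$. The procedure tries a point slightly to the left of the vertex of $\psi_j$, and accepts it if it has not passed the smaller root. It then combines the $n$ points $\ell^j(s_j)$ and applies $C$ once. We denote the error of the Newton step by $s_j^*=\mu_j-\Ne(\vx)_j$.

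\begin{lemma}\label{lem:safe}
Algorithm~\ref{alg:step} is well defined, $\Ne(\vx)\le\vy\le\vz\le\mu$, and $\vz$ is safe. Moreover, $\psi_j(0)\ge0\ge\psi_j(s_j^*)$ for all $j$. If $\mu-\vx\le\lambda\vv$, then $\mu-\Ne(\vx)\le\frac\lambda2\vv$.
\end{lemma}
\begin{proof}
Since $0\le B\le f'(\mu)$, the matrix $A$ exists and is nonnegative. So $\va\ge\vzero$ and $\psi_j(0)\ge0$, and $C$ is monotone on vectors $\ge\vx$. Also $C(\mu)=\mu$. By Lemma~\ref{lem:paths}(a),
\begin{equation}\label{eq:pre}
s\ge0\text{ and }\psi_j(s)\ge0\quad\Longrightarrow\quad\ell^j(s)\le C(\ell^j(s)).
\end{equation}
The same lemma applied to $\mu-\Ne(\vx)=A\,Q(\mu-\vx)$ gives $\ell^j(s_j^*)\le\mu$, with equality in component~$j$. Hence $\psi_j(s_j^*)\le0$.

If $s_j>0$, then $\psi_j$ is strictly decreasing on $[0,s_j]$ and $\psi_j(s_j)\ge0$. So in all cases $s_j\le s_j^*$ and $\psi_j(s_j)\ge0$. It follows that $\ell^j(s_j)\le\vy\le\mu$ and, by~\eqref{eq:pre}, that $\ell^j(s_j)\le C(\vy)$ for all~$j$. Thus $\vy\le C(\vy)=\vz\le\mu$. By~\eqref{eq:taylor}, $f(\vz)-\vz=Q(\vz-\vx)-Q(\vy-\vx)\ge\vzero$.

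The last claim is from~\cite{EKL}. We have $2Q(\mu-\vx)\le\lambda(f'(\mu)-B)\vv\le\lambda(\Id-B)\vv$, and it remains to multiply by~$A$.
\end{proof}

\subsection{The algorithm}

So every step gains one bit. The key to the paper is that a step gains many bits, except near a few \emph{thresholds}. The proof is in Appendix~\ref{app:key}.

\begin{proposition}\label{prop:key}
There is a set $\Theta$ of at most $5n$ positive reals, depending only on $f$ and $\vv$, with the following property. Let $0<\delta\le\frac12$ and $R=256n^2/\delta^5$, and let $\lambda>0$ be such that $[\lambda/R,\lambda R]$ does not meet $\Theta$. If $\vx$ is safe and $\mu-\vx\le\lambda\vv$, then
\[
\mu-\step(\vx,\delta)\le2\delta\lambda\vv .
\]
\end{proposition}

The thresholds are unknown to us, but a badly chosen margin does no harm. Algorithm~\ref{alg:solve} therefore runs through all margins $2^{-b}$, with $b$ a power of two, first in ascending and then in descending order of~$b$. The ascending half moves away from one threshold, and the descending half approaches the next.

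\begin{algorithm}[ht]
\KwIn{noncritical SPP $f$, integer $K\ge2$}
\KwOut{safe vector $\vx$}
$b_0\leftarrow$ the least power of two with $2^{b_0}\ge256n^2$\;
$b_1\leftarrow$ the least power of two with $b_1\ge\max\{K,b_0\}$\;
$\vx\leftarrow\vzero$\;
\For{$5n+1$ {\upshape rounds}}{
 repeat $7b_0$ times: $\vx\leftarrow\step(\vx,\frac12)$\;
 \For{$b=b_0,2b_0,4b_0,\ldots,b_1,\ b_1,\ldots,4b_0,2b_0,b_0$}{
  repeat $28$ times: $\vx\leftarrow\step(\vx,2^{-b})$\;}
 repeat $7b_0$ times: $\vx\leftarrow\step(\vx,\frac12)$\;
}
\caption{Procedure \texttt{solve}}\label{alg:solve}
\end{algorithm}

\begin{theorem}\label{thm:solve}
Let $f$ be noncritical, and let $\vv$ be a cone vector with $\mu_f\le\lambda_0\vv$. Algorithm~\ref{alg:solve} performs $O(n\log(nK))$ steps, hence $O(n^4\log(nK))$ arithmetic operations, and returns a safe $\vx$ with $\mu_f-\vx\le2^{-K}\lambda_0\vv$.
\end{theorem}
\begin{proof}
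The margins are obtained by repeated squaring, so the cost is as stated. Define the \emph{level} of $\vx$ as the supremum of all $t$ with $\mu-\vx\le2^{-t}\lambda_0\vv$. It is nonnegative at the start, and every step raises it by at least~$1$. The numbers $\log(\lambda_0/\theta)$ for $\theta\in\Theta$ cut $[0,K]$ into at most $5n+1$ intervals. Let $[t_0,t_1]$ be one of them. It suffices to show that a round starting at level at least $t_0$ ends at level at least~$t_1$.

If $t_1-t_0<14b_0$, the steps with margin $\frac12$ achieve this. Otherwise let $b^*\le b_1$ be the largest power of two with $14b^*\le t_1-t_0$. For $\delta=2^{-b}$ and $b\ge b_0$ we have $R\le2^{6b}$. By Proposition~\ref{prop:key}, a step with this margin from a level in $[t_0+7b,\,t_1-7b]$ gains at least $b-1\ge b/2$. So $28$ such steps gain $14b$ or reach $t_1-7b$.

The first $7b_0$ steps of the round reach $t_0+7b_0$. In the ascending half, each $b<b^*$ leads from $t_0+7b$ to $t_0+14b\le t_1-7b$. Then $b^*$ leads from $t_0+7b^*$ to $t_1-7b^*$, because $t_1-t_0<28b^*$. In the descending half, each $b<b^*$ leads from $t_1-14b\ge t_0+7b$ to $t_1-7b$. The last $7b_0$ steps reach~$t_1$.
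\end{proof}

\section{Approximating $\mu_f$ for arbitrary SPPs}\label{sec:general}

A critical SPP need not have a cone vector. We therefore apply Algorithm~\ref{alg:solve} to $(1-\eta)f$ for a tiny $\eta>0$. The cost in Theorem~\ref{thm:solve} is logarithmic in the number of bits, so we can afford a doubly exponentially small~$\eta$.

\subsection{Computing lower and upper bounds}

We use effective quantifier elimination~\cite[Theorem~14.16]{BPR}. Let a subset of $\mathbb R$ be defined by an existential formula with $n$ quantified variables, whose polynomials have degree at most $3$ and integer coefficients of at most $\tau$ bits. Then the set has a quantifier-free description with integer coefficients of $\tau2^{O(n)}$ bits. By Cauchy's root bound, every nonzero boundary point $t$ of the set satisfies $\big|\log|t|\big|\le\tau2^{O(n)}$.

\begin{lemma}\label{lem:sep}
There is an absolute integer constant $c$ such that the following holds with $N=L2^{cn}$.
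\begin{itemize}
\item[(a)] If $f$ is feasible, then $2^{-N}\le(\mu_f)_i\le2^N$ for all $i$. If $r\ne(\mu_f)_i$ is a rational number with at most $L$ bits, then $|(\mu_f)_i-r|\ge2^{-N}$.
\item[(b)] If $f$ is feasible, $m\ge1$ and $0<\eta\le2^{-(N+m)2^{cn}}$, then $\mu_{(1-\eta)f}\ge(1-2^{-m})\mu_f$.
\item[(c)] If $f$ is infeasible and $0<\eta\le2^{-N2^{cn}}$, then $(1-\eta)f$ has no post-fixed point in $[0,2^N]^n$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The set $\{t\mid\exists\vx\ge\vzero:\ f(\vx)\le\vx,\ \vx_i\le r+t\}$ has the boundary point $(\mu_f)_i-r$. The case $r=0$ gives the first claim.

(b) By (a) there is a rational $r$ with $O(N+m)$ bits and $(1-2^{-m})(\mu_f)_i\le r<(\mu_f)_i$. The set
\[
\{\eta\in[0,1]\mid\exists\vx\ge\vzero:\ (1-\eta)f(\vx)\le\vx,\ \vx_i\le r\}
\]
consists of those $\eta$ with $(\mu_{(1-\eta)f})_i\le r$. As $\eta$ decreases to $0$, the vectors $\mu_{(1-\eta)f}\le\mu_f$ increase to a fixed point of $f$, hence to~$\mu_f$. So the infimum of the set is a positive boundary point.

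(c) The set of those $\eta\in[0,1]$ for which such a post-fixed point exists is compact, contains $1$, and does not contain~$0$. So its minimum is a positive boundary point.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f$ be any SPP and let $k\ge1$. With $O(n^4(n+\log L+\log k))$ arithmetic operations one can decide whether $f$ is feasible and, if so, compute rational vectors with
\[
\lb\le\mu_f\le\ub\le(1+2^{-k})\,\lb .
\]
With $O(n^4(n+\log L))$ operations one can decide, for all $i$ and a given rational $r$ with at most $L$ bits, whether $(\mu_f)_i$ is less than, equal to, or greater than~$r$.
\end{theorem}
\begin{proof}
First let $f$ be feasible, $\mu=\mu_f$, and let $m$ be a power of two. Let $h$ be the least power of two with $h\ge(N+m+1)2^{cn}$, and compute $\eta=2^{-h}$ by repeated squaring. Put $g=(1-\eta)f$, $\nu=\mu_g$ and $\vv=\mu-\nu$. From $\nu=(1-\eta)f(\nu)\le(1-\eta)\mu$ we get $\eta\mu\le\vv\le\mu$. By~\eqref{eq:taylor},
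\[
g'(\nu)\vv\le g(\mu)-g(\nu)=\vv-\eta\mu\prec\vv .
\]
So $g$ is noncritical, $\vv$ is a cone vector of $g$, and $\nu\le\vv/\eta$. By Theorem~\ref{thm:solve}, the vector $\vx=\solve(g,2h)$ satisfies $\vzero\le\nu-\vx\le\eta\vv\le2^{-m-1}\mu$. Lemma~\ref{lem:sep}(b) gives $\mu-\nu\le2^{-m-1}\mu$. Hence
\begin{equation}\label{eq:approx}
(1-2^{-m})\mu\le\vx\le\mu ,
\end{equation}
at a cost of $O(n^4(n+\log L+\log m))$ operations. In each of the following applications, $m$ is the least power of two that satisfies the stated inequality.

For the bounds take $m\ge k+1$, and return $\lb=\vx$ and $\ub=\vx/(1-2^{-m})$.

For the comparison take $m\ge2N+2$, so that $\|\mu-\vx\|\le2^{-N-2}$. By Lemma~\ref{lem:sep}(a), $\mu_i=r$ iff $|\vx_i-r|<2^{-N-1}$. Otherwise $\mu_i-r$ and $\vx_i-r$ have the same sign.

To decide feasibility, run the same computation with $m\ge N2^{cn}$. Accept iff no division by zero occurs, $\vx\in[0,2^N]^n$, and $(1-2^{-m})f(\vx)\le\vx$. A feasible $f$ is accepted by~\eqref{eq:approx} and Lemma~\ref{lem:sep}(a), since $f(\vx)\le\mu$. An infeasible $f$ is rejected by Lemma~\ref{lem:sep}(c).
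\end{proof}

\subsection{Deciding termination of recursive Markov chains}

A decision procedure that uses polynomially many arithmetic operations can be simulated in polynomial time with an oracle for PosSLP~\cite{ABKM}. The next lemma removes the adaptivity. We make no claim to its novelty, and include a proof in Appendix~\ref{app:slp}.

\begin{lemma}\label{lem:slp}
Every language in $\mathrm P^{\mathrm{PosSLP}}$ is polynomial-time many-one reducible to PosSLP.
\end{lemma}

Etessami and Yannakakis~\cite{EY} construct from an RMC, in polynomial time, an SPP whose least fixed point consists of the termination probabilities, that is, the probabilities of terminating at a given exit from a given vertex. They also reduce PosSLP, for every fixed $\epsilon>0$, to the problem of distinguishing a termination probability equal to $1$ from one that is at most~$\epsilon$. Together with Theorem~\ref{thm:main} and Lemma~\ref{lem:slp} this gives:

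\begin{corollary}\label{cor:posslp}
The following problems are polynomial-time many-one equivalent to PosSLP:
\begin{itemize}
\item[(1)] given an SPP $f$, an index $i$ and a rational $r$, decide whether $f$ is feasible and $(\mu_f)_i\ge r$;
\item[(2)] given an RMC, decide whether a given termination probability equals $1$;
\item[(3)] given an RMC and a rational $r$, decide whether a given termination probability is at least $r$.
\end{itemize}
\end{corollary}

\subsection{Case study: A family of hard PSPs}

For an integer $u\ge2$ consider the PSP
\[
X_1=\frac12X_1^2+\frac{u-1}{2u}\qquad\qquad X_2=\frac{u-1}{u}X_1X_2+\frac1u .
\]
Its normal form has four variables and size $\Theta(\log u)$. Its least solution is given by $\mu_1=1-u^{-1/2}$ and $\mu_2=u^{-1/2}/(1+u^{-1/2}-u^{-1})$. A height argument, of a kind familiar from lower bounds for square roots (cf.~\cite{MST}), shows that Theorem~\ref{thm:main} is optimal for fixed~$n$.

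\begin{proposition}\label{prop:lower}
Computing vectors with $\lb\le\mu_f\le\ub\le(1+2^{-k})\lb$ requires $\Omega(\log L+\log k)$ arithmetic operations in the worst case, even for PSPs with four variables.
\end{proposition}
\begin{proof}
Every input is an integer polynomial in $u$ whose coefficients have absolute sum $O(L+k)$. An operation on quotients of polynomials turns a bound $H$ on these sums into $2H^2$. So after $t$ operations every value is a quotient of two integer polynomials in $u$ with sums at most $H=(O(L+k))^{2^t}$. It suffices to show $\log H=\Omega(\max\{L,k\})$.

If $k\ge L$, take $u=2$. As $\mu_1$ is a quadratic irrational, $\lb_1$ has a denominator of size $2^{\Omega(k)}$. The polynomials have degree at most $2^t$, so this denominator is at most $2^{2^t}H\le H^2$.

If $L>k$, take $u=2^{\Theta(L)}$, and suppose $u\ge2H$. A polynomial of degree $d$ as above then has absolute value between $u^d/2$ and $Hu^d$. So $\lb_2$ is within a factor $2H$ of an integer power of~$u$. But $\frac12u^{-1/2}\le\lb_2\le u^{-1/2}$, which forces $H\ge\sqrt u/4$.
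\end{proof}

\section{Approximating $\mu_f$ for PSPs with inexact arithmetic}\label{sec:psp}

For a PSP no perturbation is needed. The components with $(\mu_f)_i=1$ can be found by Gaussian elimination, one strongly connected component at a time~\cite{EGK}, and replaced by~$1$. So let $\vzero\prec\mu\prec\vone$, where $\mu=\mu_f$, and put $\vv=\vone-\mu$ and $M=f'(\mu)$. It is shown in~\cite{ESY} that $\rho(M)<1$ and $\min_i\vv_i\ge2^{-O(L)}$.

By~\eqref{eq:taylor}, the vector $\vu=(\Id-M)\vv$ equals $\vone-f(\vone)+Q(\vv)$. So $\vv$ is a cone vector. Moreover, $\vu_i\ge2^{-O(L)}$ if $f_i$ is a product or has coefficient sum less than~$1$. Every variable reaches such an equation along a simple path of affine equations, since otherwise its value would be~$1$. Hence $\sum_{j<n}M^j\vu\ge2^{-O(L)}\vone$, while $(\Id-M)^{-1}\sum_{j<n}M^j\vu\le n\vv$. We can therefore fix a power of two $\Gamma=2^{O(L)}$ with
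\[
\vone\le\Gamma\vv\qquad\text{and}\qquad\|(\Id-f'(\vx))^{-1}\|\le\Gamma\quad\text{for all }\vzero\le\vx\le\mu .
\]

\begin{theorem}\label{thm:psp}
Let $f$ be a PSP with $\vzero\prec\mu_f\prec\vone$. Vectors with $\lb\le\mu_f\le\ub$, $\|\ub-\lb\|\le2^{-k}$ and $f(\ub)\le\ub$ can be computed
\begin{itemize}
\item[(a)] with $O(n^4\log L+n^3\log k)$ arithmetic operations;
\item[(b)] in time $n^{O(1)}(L+k)\log^{O(1)}(L+k)$ on a Turing machine. In this case $\lb_i<f_i(\lb)$ whenever $\lb_i>0$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\theta=2^{-k-1}\Gamma^{-2}$. It suffices to find a safe $\vx$ with $\|\mu-\vx\|\le\theta/2$. Indeed, put $A=(\Id-f'(\vx))^{-1}$, $\lb=\vx$ and $\ub=\vx+\theta A\vone$. Then $\|\ub-\lb\|\le2^{-k}$ and
\[
f(\ub)-\ub=f(\vx)-\vx-\theta\vone+\theta^2Q(A\vone)\le(\theta/2-\theta+\theta^2\Gamma^2)\vone\le\vzero .
\]

(a) Apply Theorem~\ref{thm:solve} with $\lambda_0=\Gamma$ and $K=3\log\Gamma+1$. The result has $\Gamma\|\mu-\vx\|\le1/(2\Gamma)$. A Newton step preserves safety, and it at least squares $\Gamma\|\mu-\vx\|$ because $\mu-\Ne(\vx)=A\,Q(\mu-\vx)$. So $O(\log k)$ further Newton steps suffice.

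(b) Choose $K=O(L+k)$ with $2^{-K}\Gamma\le\theta/2$. Choose $\zeta=2^{-O(L+k)}$, a power of two, such that $\xi=4\zeta\Gamma^2$ satisfies $3\xi\le2^{-K}\Gamma$. To \emph{round} a safe $\vx$, round $\vx-3\zeta A\vone$ down to multiples of $\zeta$ and replace negative entries by~$0$. The result $\tilde\vx$ satisfies
\[
\vzero\le\vx-\tilde\vx\le3\zeta A\vone+\zeta\vone\le\xi\vv .
\]
The row sums of $f'(\vx)$ are at most $2$, so
\[
f(\tilde\vx)\ge f(\vx)-f'(\vx)(\vx-\tilde\vx)\ge\vx-3\zeta(A-\Id)\vone-2\zeta\vone\succ\vx-3\zeta A\vone .
\]
Thus $\tilde\vx$ is safe, and $\tilde\vx_i<f_i(\tilde\vx)$ whenever $\tilde\vx_i>0$.

Now run $\solve(f,K)$, but perform every step twice and round after each execution. If an exact step guarantees an error of at most $\lambda\vv$, the two rounded steps guarantee $((\lambda+\xi)/2+\xi)\vv\le\max\{\lambda,3\xi\}\vv$. So the estimates in the proof of Theorem~\ref{thm:solve} remain valid up to level~$K$. There are $O(n\log(L+k))$ steps, and each consists of $O(n^3)$ operations on numbers with $n^{O(1)}(L+k)$ bits.
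\end{proof}

The output of (b) certifies itself, in the manner of~\cite{EGK}. The inequality $f(\ub)\le\ub$ implies $\mu\le\ub$. For the lower bound, one checks $\vzero\le\lb\le\vone$ and the strict inequalities. Let $t\in[0,1]$ be least with $\lb\le\mu+t\vv$. If $t$ were positive, equality would hold in some component $i$, and convexity in $t$ would give $f_i(\lb)\le f_i(\mu+t\vv)\le\mu_i+t\vv_i=\lb_i$, a contradiction. So $\lb\le\mu$.

\section{Conclusions}\label{sec:concl}

The least fixed point of every SPP can be approximated to doubly exponential accuracy, and compared exactly with rational numbers, using polynomially many arithmetic operations. The exponential behaviour of Newton's method is therefore not inherent in the problem, and termination of RMCs is exactly as hard as PosSLP.

Our bounds are optimal in $L$ and $k$ for fixed~$n$. We do not claim that the polynomial in $n$ is optimal, and we have not tested the algorithm experimentally. Proposition~\ref{prop:lower} rules out a strongly polynomial algorithm for relative error. Whether one exists for PSPs with absolute error is a question that we leave open.

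\appendix

\section{Proof of Proposition~\ref{prop:key}}\label{app:key}

Let $V$ be the diagonal matrix with diagonal $\vv$, and replace $f(X)$ by $V^{-1}f(VX)$. This preserves the normal form. It replaces $\psi_j(s)$ by $\psi_j(\vv_js)/\vv_j$, so Algorithm~\ref{alg:step} commutes with the rescaling. We may therefore assume $\vv=\vone$. Then $M=f'(\mu)$ satisfies $M\vone\le\vone$. If $f_i$ is a product, we have $\mu_i=q_i\mu_{i'}\mu_{i''}$ and $q_i(\mu_{i'}+\mu_{i''})\le1$, and so
\begin{equation}\label{eq:children}
\mu_i\le\min\{\mu_{i'},\mu_{i''}\}.
\end{equation}

\subsection{The thresholds}

We use the directed matrix-tree theorem~\cite{Tut}. For a square matrix $J$ indexed by a set $T$, it states that
\begin{equation}\label{eq:tree}
\det J=\sum_\pi\prod_{i\in T}\omega_{i,\pi(i)},\qquad\omega_{ij}=-J_{ij}\ \ (j\in T),\qquad\omega_{i\bot}=(J\vone)_i ,
\end{equation}
where $\pi$ ranges over the maps $T\to T\cup\{\bot\}$ without cycles, loops included.

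Let $\Delta$ be the diagonal matrix with entries $2q_i$. For $T\subseteq\{1,\ldots,n\}$ put
\[
\chi_T(\lambda)=\det\,(\Id-M+\lambda\Delta)_{TT}=\sum_mc_m\lambda^m .
\]
By~\eqref{eq:tree} all $c_m$ are nonnegative, and $c_0>0$ because $\rho(M)<1$. Let $Y_{T,\lambda}$ be a random variable that takes the value $m$ with probability $c_m\lambda^m/\chi_T(\lambda)$. (It counts certain roots of a random spanning forest, cf.~\cite{AG}.) For fixed $T$ and $m\ge1$, write $F_m(\lambda)=\Pr[Y_{T,\lambda}\ge m]$. Then
\begin{equation}\label{eq:odds}
\frac1\lambda\cdot\frac{F_m(\lambda)}{1-F_m(\lambda)}=\frac{\sum_{j\ge m}c_j\lambda^{j-m}}{\sum_{j<m}c_j\lambda^{j-m+1}}\quad\text{is nondecreasing in }\lambda .
\end{equation}
So each $F_m$ is nondecreasing, and hence so is the mean
\[
S_T(\lambda)=\sum_{m\ge1}F_m(\lambda)=\lambda\chi_T'(\lambda)/\chi_T(\lambda)\in[0,|T|].
\]
Define $T(\lambda)=\{i\mid\mu_i>\lambda\}$ and $S(\lambda)=S_{T(\lambda)}(\lambda)+n-|T(\lambda)|$.

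\begin{lemma}\label{lem:mono}
The function $S:(0,\infty)\to[0,n]$ is nondecreasing.
\end{lemma}
\begin{proof}
The set $T(\lambda)$ shrinks as $\lambda$ grows, so it suffices to show $S_T(\lambda)\le S_{T\setminus\{j\}}(\lambda)+1$ for all $j\in T$. Let $\hat Z$ be the inverse of $(\Id-M+\lambda\Delta)_{TT}$. It is nonnegative and satisfies $\hat Z\lambda\Delta_{TT}\vone\le\vone$. Lemma~\ref{lem:paths}(b), applied to $((\Id+\lambda\Delta)^{-1}M)_{TT}$, gives $\hat Z_{ij}\le\hat Z_{jj}$. By Cramer's rule $\hat Z_{jj}=\chi_{T\setminus\{j\}}/\chi_T$. Therefore
\[
S_T(\lambda)-S_{T\setminus\{j\}}(\lambda)=-\frac{\lambda}{\hat Z_{jj}}\frac{d\hat Z_{jj}}{d\lambda}=\sum_{i\in T}\hat Z_{ji}\lambda\Delta_{ii}\frac{\hat Z_{ij}}{\hat Z_{jj}}\le1 .\qedhere
\]
\end{proof}

Let $\Theta$ consist of $\mu_1,\ldots,\mu_n$ and of those numbers $\inf\{\lambda>0\mid S(\lambda)>m/4\}$, for $m=0,\ldots,4n-1$, that are positive and finite. Then $|\Theta|\le5n$.

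From now on $\delta$, $R$, $\lambda$ and $\vx$ are as in the proposition. Put $T=T(\lambda)$, and let $U$ be its complement. Then $\mu_i>R\lambda$ on $T$ and $\mu_i<\lambda/R$ on~$U$. The function $S_T$ varies by at most $\frac14$ on $[\lambda/R,\lambda R]$, and hence so does each $F_m$.

\begin{lemma}\label{lem:conc}
There is an $m$ with $\Pr[Y_{T,\lambda}\ne m]\le6/R$.
\end{lemma}
\begin{proof}
Let $m$ be largest with $F_m(\lambda)>\frac12$, where $F_0=1$. Then $F_{m+1}(\lambda R)\le\frac34$, so $F_{m+1}(\lambda)\le3/R$ by~\eqref{eq:odds}. If $m\ge1$, then $F_m(\lambda/R)\ge\frac14$, so $1-F_m(\lambda)\le3/R$ by~\eqref{eq:odds}.
\end{proof}

\subsection{The linearization at the error bound}

We compare $\vx$ with the vector $\ux=\max\{\vzero,\mu-\lambda\vone\}\le\vx$. Put
\[
\uB=f'(\ux),\quad P=\uB_{TT},\quad \vc=\uB_{TU}\vone,\quad D=\lambda\Delta_{TT},\quad Z=(\Id-P)^{-1},\quad G=ZD .
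\]
Let $W^j$ be the $j$-th column of $Z$ divided by $Z_{jj}$. Let $\Pi$ be the set of those $i\in T$ for which $f_i$ is a product. For $i\in\Pi$ we have $i',i''\in T$ by~\eqref{eq:children}. Row $i$ of $\uB$ then has weight $q_i(\mu_{i''}-\lambda)$ on $i'$ and weight $q_i(\mu_{i'}-\lambda)$ on~$i''$. The affine rows of $\uB$ and $M$ agree. Consequently
\begin{equation}\label{eq:rows}
(1-1/R)M_{TT}\le P\le M_{TT},\qquad P\vone+D\vone=M_{TT}\vone,\qquad(\Id-P)\vone\ge\vc+D\vone .
\end{equation}
In particular $Z\vc\le\vone$, $G\vone\le\vone$ and $W^j\le\vone$. Also $G_{ji}=W^i_jG_{ii}\le G_{ii}$, and the columns of $G$ outside $\Pi$ vanish.

\begin{lemma}\label{lem:trace}
$\tr G-\tr G^2\le12n^2/R$.
\end{lemma}
\begin{proof}
By~\eqref{eq:rows}, the matrices $\Id-P+(s-1)D$ and $\Id-M_{TT}+sD$ have the same row sums, and their off-diagonal entries differ by factors in $[1-1/R,1]$. Note that $(1-1/R)^n\ge\frac12$. So by~\eqref{eq:tree}, the coefficient of $s^j$ in $\det(\Id-P+(s-1)D)$ lies between $\frac12c_j\lambda^j$ and $c_j\lambda^j$. Dividing this polynomial by its value at $s=1$, we see that $\det(\Id+(s-1)G)$ is the generating function of a random variable $Y'\in\{0,\ldots,n\}$. With $m$ from Lemma~\ref{lem:conc}, it satisfies $\Pr[Y'\ne m]\le12/R$. So the variance of $Y'$ is at most $12n^2/R$. Expanding the determinant at $s=1$ gives $\mathbb E[Y']=\tr G$ and $\mathbb E[Y'(Y'-1)]=(\tr G)^2-\tr G^2$. So the variance equals $\tr G-\tr G^2$.
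\end{proof}

For $i\in\Pi$ and $j\in T$ define
\[
\epsilon_i=2-W^i_{i'}-W^i_{i''},\qquad\tau_j=\sum_{i\in\Pi}G_{ji}W^j_{i'}W^j_{i''}\in[0,1].
\]
We will see that the jump in direction $j$ is accurate if $\tau_j$ is close to~$1$. The next lemma says that the other directions carry little weight.

\begin{lemma}\label{lem:weight}
$E:=\sum_{i\in\Pi}G_{ii}\epsilon_i\le4n/R$ \ and \ $\sum_{j\in\Pi}G_{jj}(1-\tau_j)\le28n^2/R$.
\end{lemma}
\begin{proof}
Let $i\in\Pi$. From $(\Id-P)Z=\Id$ and $P\vone\le\vone$ we get
\[
1/Z_{ii}=1-\sum_mP_{im}W^i_m\ge\sum_mP_{im}(1-W^i_m)\ge q_i\lambda(R-1)\epsilon_i .
\]
So $G_{ii}\epsilon_i=2q_i\lambda Z_{ii}\epsilon_i\le2/(R-1)\le4/R$, which is the first claim.

By Lemma~\ref{lem:paths}(a),
\[
W^j_{i'}W^j_{i''}\ge W^i_{i'}W^i_{i''}(W^j_i)^2\ge(W^j_i)^2-\epsilon_i\ge2W^j_i-1-\epsilon_i .
\]
Put $\sigma_j=\sum_iG_{ji}W^j_i$. Summing with the weights $G_{ji}$ gives $1-\tau_j\le2(1-\sigma_j)+E$. Moreover, $G_{jj}\sigma_j=\sum_iG_{ji}G_{ij}=(G^2)_{jj}$. So the second sum is at most $2(\tr G-\tr G^2)+nE$, and Lemma~\ref{lem:trace} applies.
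\end{proof}

\subsection{The error after one step}

We now turn to the run of Algorithm~\ref{alg:step} on~$\vx$, with $B=f'(\vx)\ge\uB$ and the notation of~\eqref{eq:chord}. Call $(\vu,\vu')$ a \emph{pair} if
\[
\vx\le\vu\le\vu'\qquad\text{and}\qquad\vu'\ge f(\vu)+B(\vu'-\vu).
\]
We do not require $\vu'\le\mu$. There are two kinds of pairs that we need.
\begin{itemize}
\item $(\vx,\ell^j(s))$ is a pair for all $s\ge0$. Indeed, $(\Id-B)(\ell^j(s)-\vx)=f(\vx)-\vx+(s/A_{jj})\ve_j$, where $\ve_j$ is the $j$-th unit vector.
\item $(\vu,C(\vu))$ is a pair whenever $\vx\le\vu\le C(\vu)$, by~\eqref{eq:chord}.
\end{itemize}
Define the normalized error $p(\vu)=(\mu-\vu)/\lambda$, and put $h(\vu)=\frac12\vone-p(\vu)_T$. Let $\phi(\vu)_i=(1-p(\vu)_{i'})(1-p(\vu)_{i''})$ for $i\in\Pi$, and $\phi(\vu)_i=0$ for $i\in T\setminus\Pi$. For $\vu\ge\vx$ we have $p(\vu)\le\vone$, and so $\phi(\vu)\ge\vzero$.

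\begin{lemma}\label{lem:pair}
Every pair $(\vu,\vu')$ satisfies:
\begin{itemize}
\item[(a)] $h(\vu')\ge\frac12G\phi(\vu)\ge\vzero$;
\item[(b)] $h(\vu')\ge h(\vu')_jW^j$ for all $j\in T$;
\item[(c)] $p(\vu')_T\le\frac1R\vone+\frac12G(\vone-\phi(\vu))$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\uB\le B$ and $\vu\le\vu'$, equation~\eqref{eq:taylor} gives
\[
\vu'\ge f(\vu)+\uB(\vu'-\vu)=f(\ux)+\uB(\vu'-\ux)+Q(\vu-\ux).
\]
Subtract this from $\mu=f(\ux)+\uB(\mu-\ux)+Q(\mu-\ux)$, divide by $\lambda$, and keep the rows in~$T$. We have $p(\vu')_U\le\frac1R\vone$. On $T$ we have $\mu-\ux=\lambda\vone$ and $\vu-\ux=\lambda(\vone-p(\vu))$. So we obtain
\[
(\Id-P)\,p(\vu')_T\le\tfrac1R\vc+\tfrac12D(\vone-\phi(\vu)).
\]
Multiplying by $Z$ gives~(c). By~\eqref{eq:rows} and $R\ge2$, the same inequality implies $(\Id-P)h(\vu')\ge\frac12D\phi(\vu)\ge\vzero$. This gives (a), and also (b) by Lemma~\ref{lem:paths}(a).
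\end{proof}

Call $j\in\Pi$ \emph{good} if $1-\tau_j\le\delta^4/16$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:good}
If $j$ is good, then $p(\ell^j(s_j))_j\le\delta$.
\end{lemma}
\begin{proof}
Note that $p(\ell^j(s))_j=(s_j^*-s)/\lambda$. We first show that every root $s\ge0$ of $\psi_j$ satisfies
\begin{equation}\label{eq:roots}
|s_j^*-s|\le\delta^2\lambda/2 .
\end{equation}
Let $\vu=\ell^j(s)$ and $t=1-p(\vu)_j=\frac12+h(\vu)_j$. Lemma~\ref{lem:pair}(b) for the pair $(\vx,\vu)$, together with $W^j\le\vone$, gives $\vone-p(\vu)_T=\frac12\vone+h(\vu)\ge tW^j$. Here $t\ge\frac12$ by Lemma~\ref{lem:pair}(a). By~\eqref{eq:pre}, $(\vu,C(\vu))$ is a pair as well, and $C(\vu)_j=\vu_j$. So Lemma~\ref{lem:pair}(a) yields $t-\frac12\ge\frac12\tau_jt^2$, that is,
\[
(1-t)^2\le(1-\tau_j)\,t^2 .
\]
Hence $|1-t|\le\frac{\delta^2}4(1+|1-t|)$. This implies $|1-t|\le\delta^2/2$, which is~\eqref{eq:roots}.

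If $s_j^*\le\delta\lambda$, the lemma holds because $s_j\ge0$. So let $s_j^*>\delta\lambda$. Since $\tau_j>0$ and $A_{TT}\ge Z$, we have $\gamma_j=\sum_iA_{ji}q_i\vw^j_{i'}\vw^j_{i''}>0$. By Lemma~\ref{lem:safe}, $\psi_j$ has roots $0\le s_-\le s_j^*\le s_+$. Its vertex $\bar s=\beta_j/(2\gamma_j)=(s_-+s_+)/2$ exceeds $\delta\lambda/2$. By~\eqref{eq:roots}, $\bar s-s_-\le\delta^2\lambda/2\le\delta\bar s$. So $(1-\delta)\bar s\le s_-$, and the algorithm sets $s_j=(1-\delta)\bar s$. Finally, $s_j^*\le\lambda/2$ by Lemma~\ref{lem:safe}, and so
\[
s_j^*-s_j=(1-\delta)(s_j^*-\bar s)+\delta s_j^*\le\delta^2\lambda/2+\delta\lambda/2\le\delta\lambda .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\vy$ and $\vz=C(\vy)$ be the vectors computed by Algorithm~\ref{alg:step}. By Lemma~\ref{lem:safe}, $(\vy,\vz)$ is a pair and $\vzero\le p(\vy)\le\frac12\vone$. So for all $i\in\Pi$,
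\[
1-\phi(\vy)_i\le p(\vy)_{i'}+p(\vy)_{i''}\le1 .
\]
If $i$ is good, Lemmas~\ref{lem:good} and~\ref{lem:pair}(b) give $h(\vy)\ge h(\ell^i(s_i))\ge(\frac12-\delta)W^i$. Hence $p(\vy)_m\le\delta+\frac12(1-W^i_m)$ for $m\in T$, and so $1-\phi(\vy)_i\le2\delta+\epsilon_i/2$.

By Lemma~\ref{lem:weight}, $\sum_{i\text{ bad}}G_{ii}\le448n^2/(\delta^4R)$. Now apply Lemma~\ref{lem:pair}(c), using $G\vone\le\vone$ and $G_{mi}\le G_{ii}$. For every $m\in T$,
\[
p(\vz)_m\le\frac1R+\delta+\frac E4+\frac12\sum_{i\text{ bad}}G_{ii}\le\delta+\frac{226n^2}{\delta^4R}\le2\delta .
\]
For $m\in U$ we have $p(\vz)_m\le1/R\le2\delta$. Thus $\mu-\vz\le2\delta\lambda\vone$.
\end{proof}

\section{Proof of Lemma~\ref{lem:slp}}\label{app:slp}

Fix a polynomial-time machine with a PosSLP oracle, and an input word. In polynomial time we can write down a circuit with constants $0$ and $1$, gates $+,-,\times$, and test gates $y\mapsto[y>0]$, whose output, $0$ or $1$, is the answer of the machine. To do so, we arithmetize the Boolean computation. Each query is evaluated by a universal straight-line program, in which operands and operations are selected by multiplying with bits computed from the query. If the circuit has $s\ge1$ gates, all its values are integers of absolute value at most $H=2^{2^s}$.

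We replace the tests by the classical scaled Newton iteration for the sign function (see~\cite[Chapter~5]{Hig}). For $0<c\le1$, the odd function $u\mapsto2cu/(c^2+u^2)$ maps $[c^2,1]$ into $[c,1]$. For $c=1$ it at least squares the distance from $1$ on $[0,1]$. Compose these functions for $c=2^{-2^i}$ with $i=s+1,s,\ldots,0$, and then $O(s)$ times for $c=1$. This yields a rational function $\sigma$, computed by $O(s)$ gates, with
\[
|\sigma(u)-\operatorname{sgn}(u)|\le\theta:=\tfrac14(3H)^{-s}\qquad\text{for }H^{-4}\le|u|\le1 .
\]
Replace every test $[y>0]$ by $\frac12+\frac12\sigma\big((y-\frac12)/(2H)\big)$. If the argument of a test has error at most $\frac14$, its result has error at most~$\theta$. An arithmetic gate turns errors of at most $e\le1$ into an error of at most $3He$. By induction, the $t$-th gate has error at most $(3H)^t\theta\le\frac14$. So the machine accepts iff the new circuit outputs a value greater than~$\frac12$.

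Finally, we eliminate divisions by computing numerators and denominators separately. If the output is $a/b$, the machine accepts iff $(2a-b)b>0$, which is an instance of PosSLP. \qed

\end{document}
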